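\documentclass[leqno,12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Cl}{{\mathrm{Cl}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Ind}{{\mathrm{Ind}}}
\newcommand{\Nm}{{\mathrm{Nm}}}
\newcommand{\Pic}{{\mathrm{Pic}}}
\newcommand{\ord}{{\mathrm{ord}}}
\newcommand{\rank}{{\mathrm{rank}}}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
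\numberwithin{equation}{section}

\begin{document}

\title{Quartic Periods, Quartic Points and\\ Twists of Rank One over Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\BQ$ with a rational $3$-isogeny. Let $F$ be a real or imaginary quadratic field in which $3$ and the bad primes of $E$ are unramified. We prove unconditionally that a positive proportion of the quadratic twists of $E$ over $F$ have Mordell--Weil rank one, analytic rank one and finite Tate--Shafarevich group. We also extend Heegner's theorem on prime congruent numbers to the fields $\BQ(\sqrt{-\ell})$, where $\ell\equiv 3\pmod 4$ is prime. The points are Heegner points attached to characters of order four of an auxiliary imaginary quadratic field, which moves with the twist. A congruence with Stark units shows that they have infinite order.
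\end{abstract}

\tableofcontents

\section{Introduction}

Call a nonzero element $d$ of a number field $F$ \emph{congruent over $F$} if the curve $dy^2=x^3-x$ has infinitely many points over $F$. For $F=\BQ$ and $d>0$, these are the areas of right triangles with rational sides. How often $d$ is congruent is a case of Goldfeld's question \cite{Go} on the ranks of the quadratic twists
$$E_d:\quad dy^2=x^3+ax+b,\qquad d\in F^\times/F^{\times 2},$$
of a fixed elliptic curve $E:y^2=x^3+ax+b$. In this paper we produce points on a positive proportion of the twists over a quadratic field $F$, which may be imaginary.

Over $\BQ$, the construction of such points began with Heegner \cite{He}. Tian \cite{Ti} and Tian--Yuan--Zhang \cite{TYZ} used genus characters to obtain criteria for $d$ with many prime factors, and Smith \cite{Sm1} deduced from \cite{TYZ} that the congruent numbers have positive lower density. Kriz and Li \cite{KL} proved that a positive proportion of the twists have rank one whenever $E$ has a rational $3$-isogeny. Smith \cite{Sm3} then determined the distribution of the $2^\infty$-Selmer coranks for every $E/\BQ$. On that basis OpenAI \cite{OA} has announced a proof of Goldfeld's conjecture over $\BQ$; see also Burungale--Tian \cite{BT}.

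Over other number fields, much is known about the Selmer groups of twists, by Bhargava--Klagsbrun--Lemke Oliver--Shnidman \cite{BKLS} and Smith \cite{Sm2}. To pass from a Selmer group of rank one to a point, one must assume that $\Sha$ is finite or construct the point. If $F$ has a complex place, there is no Shimura curve attached to $F$ on which to look for it. Koymans--Pagano \cite{KP} and Zywina \cite{Zy} construct curves of rank one over every number field, but in sparse families. We know of no unconditional example in the literature of an elliptic curve over a field with a complex place for which a positive proportion of the quadratic twists have positive rank.

To state the results, let $F$ be a quadratic field of discriminant $D$, with conjugation $d\mapsto\bar d$. We order the classes $d\in F^\times/F^{\times2}$ by the norm $\|d\|$ of the relative discriminant of $F(\sqrt d)/F$. The number of classes with $\|d\|\le X$ is asymptotic to a positive multiple of $X$, and only $O(X^{1/2})$ of them come from $\BQ^\times$. A \emph{positive proportion} means a set of positive lower density. The property we want is
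\begin{equation}\label{rankone}
\rank\, E_d(F)=\ord_{s=1}L(E_d/F,s)=1\quad\text{and}\quad \#\Sha(E_d/F)<\infty .
\end{equation}

\begin{thm}\label{main}
Let $E/\BQ$ be an elliptic curve of conductor $N$ with a rational $3$-isogeny. Assume that $3\nmid D$, and that the Hilbert symbol $(-1,D)_\ell$ equals $1$ for every prime $\ell\mid N$. Both conditions hold if $\gcd(D,3N)=1$. Then \eqref{rankone} holds for a positive proportion of $d\in F^\times/F^{\times2}$.
\end{thm}

The theorem comes from a criterion in terms of class numbers. Say that $d\in F^\times$ is \emph{dihedral} if its norm $n=d\bar d$ is not a rational square and $Dn<0$. For such $d$ we put
$$h(d):=\#\Cl(F(\sqrt d))/\#\Cl(F).$$
This is an integer, because $F(\sqrt d)$ is not Galois over $\BQ$ and so does not lie in the Hilbert class field of $F$. Note that $-3d$ is dihedral when $d$ is.

\begin{thm}\label{crit}
Let $E/\BQ$ be an elliptic curve of conductor $N$ with a rational point of order $3$. Let $d\in F^\times$ be dihedral, and assume that
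\begin{enumerate}[(a)]
\item $3\nmid D$, and every prime of $F$ above $3$ is inert in $F(\sqrt d)$;
\item every prime $\ell\ne3$ dividing $N$ ramifies in $F(\sqrt d)$, and $Dd\bar d$ is a square in $\BQ_\ell$.
\end{enumerate}
If $3\nmid h(d)h(-3d)$, then \eqref{rankone} holds.
\end{thm}

The same method at the prime $2$ applies to the congruent number curve. It gives an analogue of the theorem that the primes $\equiv5\pmod 8$ are congruent numbers.

\begin{thm}\label{heegner}
Let $E$ be the curve $y^2=x^3-x$, and let $F=\BQ(\sqrt{-\ell})$ for a prime $\ell\equiv3\pmod4$. Let $d\in O_F$ generate an odd power of a prime ideal $\fq\nmid2$ which is split over $\BQ$. Assume that $d$ is a square modulo $4$, and is not a square in any completion of $F$ above $2$. Then \eqref{rankone} holds. In particular, $d$ is congruent over $F$.
\end{thm}

The condition at $2$ depends only on $d$ modulo $8$, so the theorem covers a set of primes $\fq$ of positive density. For example, take $\ell=3$, $\zeta=e^{2\pi i/3}$ and $d=1+4\zeta$, which has norm $13$. Then $E_d(F)$ contains a point with $x=(5+8\zeta)/3$.

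We prove these theorems by replacing the genus characters of \cite{TYZ} with characters of order four. For dihedral $d$, the L-function of $E_d/F$ is that of $E$ twisted by a quartic ring class character $\chi$ of the imaginary quadratic field $K=\BQ(\sqrt{Dn})$. The associated Heegner point is what we call the \emph{quartic point}. Its $p$-adic logarithm is congruent to the \emph{quartic period} of an Eisenstein series (Theorem \ref{cong}). That period is the logarithm of an elliptic unit over $K$. Comparing two formulae for $L'(\chi,0)$ expresses it through the class number and the relative unit of $F(\sqrt d)$ (Theorem \ref{period}). The moving field $K$ has then disappeared, and one can average over the quadratic extensions of the fixed field $F$.

The separate ingredients have a history. Passing between the quadratic subfields of a dihedral field is a classical device in the study of Stark's conjecture; see Shintani \cite{Sh}. Darmon--Rotger--Zhao \cite{DRZ} and Guitart--Rotger--Zhao \cite{GRZ} use a similar passage to construct points on curves over totally real fields. Eisenstein congruences for Heegner points go back to Mazur \cite{Ma} and Gross \cite{Gr}. We follow the version of Kriz \cite{Kr} and Kriz--Li \cite{KL}, which rests on the $p$-adic logarithm formula of Bertolini--Darmon--Prasanna \cite{BDP}. Theorem \ref{main} is the counterpart over $F$ of the rank one theorem of \cite{KL}, which is the closest earlier work.

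\begin{remark}
These results fall short of Goldfeld's conjecture over $F$, which predicts \eqref{rankone} for almost all twists of root number $-1$. Our proof reaches at least $2/3$ of the twists in a family defined by finitely many local conditions. The congruent number curve has no rational $3$-isogeny, and for it we obtain only the prime twists of Theorem \ref{heegner}. The obstacle is that the power of $2$ dividing $h(d)$ grows with the number of prime factors of $d$, while our congruence holds modulo $4$.
\end{remark}

Theorem \ref{main} also has a consequence in which $F$ does not appear. It applies, for instance, to the Fermat cubic $x^3+y^3=1$.

\begin{cor}
Let $E/\BQ$ be an elliptic curve with a rational $3$-isogeny. Then a positive proportion of all quartic fields, ordered by absolute discriminant, are generated by the coordinates of a point of infinite order on $E$.
\end{cor}

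\begin{proof}
Fix $F$ with $\gcd(D,3N)=1$. Let $L=F(\sqrt d)$ be non-Galois over $\BQ$, with $d$ satisfying \eqref{rankone}. Then $E(L)$ has a point of infinite order which is not defined over $F$. This point generates $L$, since $F$ is the only intermediate field. The absolute discriminant of $L$ is $D^2\|d\|$, and each isomorphism class of $L$ arises from at most two classes $d$. The number of quartic fields of absolute discriminant at most $X$ is $O(X)$, and $o(X)$ of them are Galois; see \cite{Bh}. Now apply Theorem \ref{main}.
\end{proof}

\section{Quartic periods and Stark units}\label{sec2}

No elliptic curve $E$ appears in this section. We define the quartic period of a dihedral element $d\in F^\times$ and compute its valuation. We regard $\overline\BQ$ as a subfield of $\BC$.

\subsection{Dihedral fields}\label{sec2.1}

Put $n=d\bar d$ and
$$L=F(\sqrt d),\qquad M=F(\sqrt d,\sqrt{\bar d}),\qquad K=\BQ(\sqrt{Dn}).$$
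The field $K$ is imaginary quadratic. Let $\eta_d$ be the quadratic character of $L/F$.

\begin{lem}\label{dihedral}
\begin{enumerate}[(1)]
\item The group $\Gal(M/\BQ)$ is dihedral of order $8$. The subgroup $\Gal(M/K)$ is generated by an element $\sigma$ of order $4$, which is nontrivial on $F$ and satisfies $\sigma\sqrt d=\sqrt{\bar d}$ and $\sigma\sqrt{\bar d}=-\sqrt d$.
\item The character $\chi$ of $\Gal(M/K)$ with $\chi(\sigma)=i$ is a ring class character, and
$$\Ind_K^\BQ\,\chi\simeq\Ind_K^\BQ\,\chi^{-1}\simeq\Ind_F^\BQ\,\eta_d.$$
\item Let $p\nmid D$ be a prime such that every prime of $F$ above $p$ is inert in $L$. Then $p$ is unramified in $M$ and split in $K$, and $\chi$ is nontrivial on the Frobenius element of either prime of $K$ above $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Neither $n$ nor $Dn$ is a rational square, so none of $n$, $d$, $\bar d$ is a square in $F$. Hence $M/\BQ$ is Galois of degree $8$, and the conjugation of $F$ extends to an automorphism $\sigma$ as stated. It has order $4$ and negates both $\sqrt D$ and $\sqrt n$, so its fixed field is $K$. The extension of the conjugation which exchanges $\sqrt d$ and $\sqrt{\bar d}$ is an involution inverting $\sigma$. This proves (1).

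The central element $\sigma^2$ acts by $-1$ on each of the three induced representations. So each is the two-dimensional irreducible representation of $\Gal(M/\BQ)$, whose determinant is the quadratic character of $K$. The determinant of $\Ind_K^\BQ\chi$ is also the product of that character with the restriction of $\chi$ to the ideles of $\BQ$. This restriction is therefore trivial, which proves (2).

In (3), the primes above $p$ are inert in both $F(\sqrt d)$ and $F(\sqrt{\bar d})$, so $p$ is unramified in $M$. A Frobenius element at $p$ equals $\sigma^2$ if $p$ splits in $F$, and has order $4$ if $p$ is inert in $F$. In either case it is a nontrivial power of $\sigma$.
\end{proof}

Let $O_c=\BZ+cO_K$, where $c$ is the least positive integer such that $\chi$ is trivial on $\widehat O_c^\times$. Let $H\supset M$ be the ring class field of $O_c$. We view $\chi$ as a character of $\Pic(O_c)$ through the Artin map $\fb\mapsto\sigma_\fb$. For no prime $\ell\mid c$ does $\chi$ factor through $\Pic(O_{c/\ell})$. Since $\Pic(O_c)$ is nontrivial, $O_c^\times=\{\pm1\}$.

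Exactly one archimedean place of $F$ splits in $L$, because $Dn<0$. So the units of $L$ whose norm to $F$ is a root of unity form a group of rank one. Let $\varepsilon$ generate this group modulo roots of unity. Then $\sigma^2\varepsilon$ equals $\varepsilon^{-1}$ up to a root of unity.

\subsection{CM points and quartic periods}\label{sec2.2}

Fix the following data:
\begin{itemize}
\item a prime $p$ as in Lemma \ref{dihedral}(3), and an embedding $\overline\BQ\hookrightarrow\BC_p$;
\item a square-free integer $R\ge1$, each prime factor of which splits in $K$ and ramifies in $L$;
\item a level $N'=N_0p^k$, where $k\ge2$ and $N_0$ is a multiple of $R^2$ with the same prime factors as $R$.
\end{itemize}
Then $p\nmid c$ and $R\mid c$. Write $v$ for the valuation on $\BC_p$ with $v(p)=1$, write $\log_p$ for Iwasawa's logarithm, and let $\fp$ be the prime of $O_c$ induced by the embedding.

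An \emph{ordinary point} is a pair $x=(A,C)$, where $A$ is an elliptic curve over $\BC_p$ with good ordinary reduction and $C$ is a cyclic subgroup of order $N_0$. Adding to $C$ the canonical (that is, connected) subgroup of order $p^k$, we regard $x$ as a point of $X_0(N')$.

\subsubsection*{CM points}

For $\ell\mid R$, identify $K\otimes\BQ_\ell$ with $\BQ_\ell\times\BQ_\ell$. For $m\mid N_0$, let $\fm_m\subset K$ be the lattice which agrees with $O_c$ away from $R$, and whose completion at $\ell\mid R$ is
$$\{(a,b):\ b\in\BZ_\ell,\ \ a-b\in (c/m)\BZ_\ell\}.$$
Then $\fm_1=O_c$, and $\fm_m/O_c$ is cyclic of order $m$. The identity $\alpha a-\beta b=\alpha(a-b)+(\alpha-\beta)b$ shows that $\fm_m$ is an $O_c$-module, and that
\begin{equation}\label{ascend}
\fm_m \text{ is an $O_{c/\ell}$-module for every prime } \ell\mid m .
\end{equation}
For an invertible fractional ideal $\fa$ of $O_c$, put
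$$x_\fa=(\BC/\fa,\ \fa\fm_{N_0}/\fa).$$
As $p$ splits in $K$, this is an ordinary point, with canonical subgroup $\fp^{-k}\fa/\fa$. By the main theorem of complex multiplication, $x_\fa\in X_0(N')(H)$ and
\begin{equation}\label{recip}
\sigma_\fb(x_\fa)=x_{\fb^{-1}\fa}.
\end{equation}

\subsubsection*{Quartic period}

Consider the modular unit
$$u(z)=\Delta(z)^p\,\Delta(p^2z)/\Delta(pz)^{p+1}$$
on $X_0(p^2)$. If $A$ has good ordinary reduction, write $u(A)$ for its value at $A$ with the canonical subgroup of order $p^2$. Define $\beta_m\in\BZ[1/R]$ by
$$\sum_{m\mid R^2}\beta_m m^{-s}=\prod_{\ell\mid R}(1-\ell^{-s})(1-\ell^{-1-s}),$$
so that $\beta_1=1$. For an ordinary point $x=(A,C)$, set
\begin{equation}\label{defU}
U(x):=-\frac1{24p}\sum_{m\mid R^2}\beta_m\log_p u(A/C[m]).
\end{equation}
The \emph{quartic period} is
$$Q(d):=\sum_{\fa\in\Pic(O_c)}\chi(\fa)\,U(x_\fa)\ \in\ \BC_p.$$

\begin{thm}\label{period}
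There is an element $\lambda\in\BQ(i)$ such that
$$Q(d)=\lambda\,\big(\log_p\varepsilon-i\log_p\sigma\varepsilon\big),\qquad
|\lambda|^2=\frac{2^e}{4p^2}\,|1-\chi(\fp)|^2\,|p-\chi(\fp)|^2\,h(d)^2.$$
Here $e=1$ if $D<0$, and $e\in\{0,2\}$ if $D>0$.
\end{thm}

\begin{prop}\label{val}
\begin{enumerate}[(1)]
\item If $p=3$ and $3\nmid h(d)h(-3d)$, then $v(Q(d))=0$.
\item If $p=2$, and $F$ and $d$ are as in Theorem \ref{heegner}, then $v(Q(d))\le1$.
\end{enumerate}
\end{prop}

In the situation of (2), the norm of $d$ is an odd power of a prime, so $d$ is dihedral. The hypothesis at $2$ says that the primes above $2$ are inert in $L$. Thus $p=2$ is an allowed choice.

\subsection{Proofs of Theorem \ref{period} and Proposition \ref{val}}

\subsubsection*{Proof of Theorem \ref{period}}

For $x_\fa=(A,C)$ we have $A/C[m]=\BC/\fa\fm_m$. Suppose that a prime $\ell$ divides $m$. By \eqref{ascend}, this curve depends only on the image of $\fa$ in $\Pic(O_{c/\ell})$. Since $\chi$ does not factor through that group, the term of \eqref{defU} indexed by $m$ contributes zero to $Q(d)$. Only $m=1$ remains, and so
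\begin{equation}\label{Qxi}
Q(d)=-\frac1{24p}\log_p\xi,\qquad
\xi:=\sum_{\fa\in\Pic(O_c)}\chi(\fa)\otimes u(\BC/\fa)\ \in\ \BQ(i)\otimes H^\times .
\end{equation}
Here and below, both $\log_p$ and $\log|\cdot|$ are extended $\BQ(i)$-linearly.

Viewing $\Delta$ as a function of lattices, we have
\begin{equation}\label{ulattice}
u(\BC/\fa)=p^{12(p-1)}\,\Delta(\fa)^p\,\Delta(\fp^{-2}\fa)/\Delta(\fp^{-1}\fa)^{p+1}.
\end{equation}
The number $\Delta(\fp^{-1}\fa)/\Delta(\fa)$ generates the ideal $\fp^{12}O_H$ for every $\fa$; see \cite[Chapter 12]{La}. So all the $u(\BC/\fa)$ generate the same ideal. As $\sum_\fa\chi(\fa)=0$, it follows that $\xi\in\BQ(i)\otimes O_H^\times$. By \eqref{recip}, $\xi$ lies in the $\chi$-eigenspace for $\Gal(H/K)$.

This eigenspace has dimension one by Dirichlet's unit theorem, since $K$ is imaginary quadratic and $\chi\neq1$. It contains
$$\xi_0:=1\otimes\varepsilon-i\otimes\sigma\varepsilon ,$$
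and $\log|\xi_0|\neq0$ by Proposition \ref{cnf}. Hence $\xi=\lambda_0\xi_0$, where
$$\lambda_0=\log|\xi|\big/\log|\xi_0|\ \in\ \BQ(i).$$

It remains to compute $\log|\xi|$. The function $\gamma(\fa)=\log\big(\Nm(\fa)^6|\Delta(\fa)|\big)$ depends only on the class of $\fa$. By \eqref{ulattice}, the difference
$$\log|u(\BC/\fa)|-\big(p\,\gamma(\fa)-(p+1)\gamma(\fp^{-1}\fa)+\gamma(\fp^{-2}\fa)\big)$$
is independent of $\fa$. Sum against $\chi$ and use Proposition \ref{klf}. This gives
$$\log|\xi|=-12\,(1-\chi(\fp))(p-\chi(\fp))\,L'(\chi,0).$$
Put $\lambda=-\lambda_0/(24p)$. The first formula of the theorem follows from \eqref{Qxi}, and the second from Proposition \ref{cnf}.

\subsubsection*{Proof of Proposition \ref{val}}

For $p=2,3$ there is only one prime of $\BQ(i)$ above $p$, so $2v(\lambda)=v(|\lambda|^2)$. Also $\chi(\fp)\in\{-1,\pm i\}$ by Lemma \ref{dihedral}(3), so $|1-\chi(\fp)|^2\in\{2,4\}$.

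Let $W$ be the completed ring of integers of the maximal unramified extension of $\BQ_p$. Then $O_M\subset W$ and $\log_p W^\times\subset pW$. Put
$$a=p^{-1}\log_p\varepsilon,\qquad b=p^{-1}\log_p\sigma\varepsilon .$$
These lie in $W$, and $Q(d)=p\lambda\,(a-ib)$.

\medskip
\noindent\emph{Case $p=3$.} Since $|3-\chi(\fp)|^2\in\{10,16\}$ and $3\nmid h(d)$, Theorem \ref{period} gives $v(3\lambda)=0$. We must show that $a-ib$ is a unit of $W$. Suppose instead that $a-ib\equiv0\pmod3$.

The Frobenius automorphism of $W$ sends $i$ to $-i$, and acts on $M$ as a power $\sigma^j$. Replacing $\varepsilon$ by $\sigma\varepsilon$ replaces $(a,b)$ by $(b,-a)$, and so multiplies $a+ib$ by $-i$. Hence Frobenius sends $a-ib$ to $(-i)^j(a+ib)$. It follows that $a+ib\equiv0\pmod 3$, and therefore $a\equiv b\equiv0\pmod 3$.

The four embeddings of $L$ in $\BC_3$ are given by the powers of $\sigma$. So $\log_3\varepsilon$ is divisible by $9$ in every completion of $L$ above $3$. These completions are unramified over $\BQ_3$, and thus $\varepsilon$ is a cube in each of them. By its definition, $\varepsilon$ is not a cube in $L$.

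We finish with Scholz's reflection argument. The roots of unity of $F$ have order prime to $3$, since $3\nmid D$. So $\Gal(L/F)$ acts by $-1$ on the nonzero class of $\varepsilon$ in $H^1(L,\mu_3)$. This class therefore comes from
$$H^1(F,\mu_3\otimes\eta_d)=H^1(F,\BF_3(\eta_{-3d})).$$
Restriction to a subgroup of index at most two is injective on cohomology with these coefficients, both globally and locally. Hence the class over $F$ is unramified outside $3$ and locally trivial above $3$. Restrict it to $L'=F(\sqrt{-3d})$. We obtain a nonzero homomorphism $\Cl(L')\to\BF_3$ on which $\Gal(L'/F)$ acts by $-1$. Then $3\mid h(-3d)$, which is a contradiction.

\medskip
\noindent\emph{Case $p=2$.} The class number of $F$ is odd, and $L/F$ is ramified only at $\fq$. Chevalley's ambiguous class number formula reads
$$\#\Cl(L)^{\Gal(L/F)}=\#\Cl(F)\big/[O_F^\times:O_F^\times\cap\Nm_{L/F}L^\times].$$
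The index is a power of $2$, so it equals $1$, and the left side is odd. A group of order $2$ acting on a nontrivial $2$-group fixes a nontrivial element. Hence $h_L=\#\Cl(L)$ is odd. Since $|2-\chi(\fp)|^2\in\{5,9\}$, Theorem \ref{period} now gives $v(2\lambda)\le1/2$.

As the index is $1$, we have $-1=\Nm_{L/F}\alpha$ for some $\alpha\in L$. Write $(\alpha)=\mathfrak A/\sigma^2\mathfrak A$ for a fractional ideal $\mathfrak A$, and let $\mathfrak A^{h_L}=(\beta)$. Then $\alpha^{h_L}\sigma^2(\beta)/\beta$ is a unit of $L$ with norm $-1$.

We claim that $a$ is a unit of $W$. Otherwise $\log_2\varepsilon\in4W$. Since $F$ is imaginary, $\varepsilon$ is a fundamental unit of $L$. Then every unit of $L$ lies in $\pm\mu\cdot(1+4O_{L_w})$, where $L_w$ is the closure of $L$ in $\BC_2$ and $\mu$ is its group of roots of unity of odd order. The field $L_w$ is quadratic over the closure of $F$. So the norm of every unit of $L$ lies in $\mu\cdot(1+4O_{L_w})$. This group does not contain $-1$, and the claim follows.

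Finally, write $a-ib=(a-b)+(1-i)b$. If $a-b$ is a unit, then $v(a-ib)=0$. If not, then $v(a-b)\ge1$ and $b$ is a unit, so $v(a-ib)=1/2$. In both cases $v(Q(d))\le1$.

\section{Quartic points}

We now prove the three theorems of the introduction. Until the proof of Theorem \ref{main}, we are in one of two cases:
\begin{itemize}
\item $E,F,d$ satisfy the hypotheses of Theorem \ref{crit}, and $(p,t)=(3,3)$;
\item $E,F,d$ satisfy the hypotheses of Theorem \ref{heegner}, and $(p,t)=(2,4)$.
\end{itemize}
In both cases $E(\BQ)$ has a subgroup of order $t$. Let $N$ be the conductor of $E$, let $R$ be the product of the primes $\ell\ne p$ dividing $N$, and let $N'=NRp^2=N_0p^k$. In the second case $N=32$ and $R=1$. These data meet the requirements of \S\ref{sec2.2}.

\subsection{Quartic points and their logarithms}

Let $f=\sum a_mq^m$ be the newform of $E$, which exists by \cite{BCDT}. Put
$$f^\flat(z)=\sum_{(m,pR)=1}a_mq^m=\sum_{m\mid Rp^2}b_m f(mz).$$
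Here the integers $b_m$ are the coefficients of the product of the inverse Euler factors of $f$ at the primes dividing $pR$. Compose a modular parametrization of $E$ with the maps $z\mapsto mz$, and add the results with the integer coefficients $b_mRp^2/m$. We obtain a morphism over $\BQ$
$$\varphi:X_0(N')\longrightarrow E,\qquad \varphi(\infty)=0,\qquad \varphi^*\omega=f^\flat\,dq/q,$$
for a suitable nonzero invariant differential $\omega$ on $E$. The \emph{quartic point} is
$$P(d):=\sum_{\fa\in\Pic(O_c)}\chi(\fa)\otimes\varphi(x_\fa)\ \in\ \BQ(i)\otimes E(H).$$
Let $\log_\omega:E(\BC_p)\to\BC_p$ be the locally analytic homomorphism with differential $\omega$. We extend it $\BQ(i)$-linearly.

\begin{thm}\label{cong}
We have $\log_\omega P(d)\equiv Q(d)\pmod{tO_{\BC_p}}$.
\end{thm}

We need two results from the literature. The first is the theorem of Gross--Zagier \cite{GZ} and Kolyvagin \cite{Ko} for arbitrary CM points. Its analytic part is due to Yuan--Zhang--Zhang \cite[Theorem 1.2]{YZZ}, and its algebraic part to Nekov\'a\v r \cite{Ne}. Neither requires the conductor of the point to be prime to the level.

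\begin{thm}[\cite{YZZ}, \cite{Ne}]\label{GZK}
Let $\varphi:X_0(N')\to E$ be a nonconstant morphism over $\BQ$ to an elliptic curve, with $\varphi(\infty)=0$. Let $x$ be a point with complex multiplication by $K$, defined over a ring class field $H$ of $K$. Let $\chi$ be a character of $\Gal(H/K)$, and let $M$ be the field that it cuts out. Assume that $E$ does not have complex multiplication by an order in a subfield of $M$, and that
$$\sum_{\rho\in\Gal(H/K)}\chi(\rho)^{-1}\otimes\rho\,\varphi(x)\ne0\quad\text{in }\BC\otimes E(H).$$
Then $L(E/K,\chi,s)$ has a simple zero at $s=1$, the $\chi$-eigenspace of $\BC\otimes E(M)$ has dimension one, and the $\chi$-eigenspace of $\BZ[\chi]\otimes\Sha(E/M)$ is finite.
\end{thm}

The second is the Davenport--Heilbronn theorem over a number field. It is due to Datskovsky--Wright \cite{DW}, and we quote it with local conditions from Bhargava--Shankar--Wang.

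\begin{thm}[{\cite[Theorems 2 and 6(a)]{BSW}}]\label{DH}
Let $\mathcal F$ be the family of quadratic extensions $L$ of a number field $F$ with prescribed completions at a finite set of places, which includes all the archimedean places. Let $r$ be the number of archimedean places of $F$ that split in the members of $\mathcal F$. Order the extensions by the norm of the relative discriminant. Then the number of members of $\mathcal F$ of norm at most $X$ is asymptotic to a positive multiple of $X$, and the average order of the $3$-torsion in the kernel of $\Nm:\Cl(L)\to\Cl(F)$ is $1+3^{-r}$.
\end{thm}

\subsection{Modular functions on the ordinary locus}

Choose a multiple $N_1\ge5$ of $N_0$ which is prime to $p$. Let $Y$ be the ordinary locus, including the cusps, in the $p$-adic formal completion of $X_1(N_1)$ over $\BZ_p$. It is a smooth affine formal curve with geometrically irreducible special fibre. Put $V=H^0(Y,O_Y)$, and let $Y^{\rm rig}$ be the generic fibre. Every ordinary point lifts to $Y^{\rm rig}(\BC_p)$, and the elements of $V$ take values in $O_{\BC_p}$ there. We use the following facts from Katz \cite{Ka1,Ka2}, which hold for every prime $p$.
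\begin{enumerate}[(1)]
\item The $q$-expansion embeds $V$ in $\BZ_p[[q]]$, with torsion-free cokernel.
\item The canonical subgroup defines an analytic map from $Y^{\rm rig}$ to $X_0(N')$, compatible with $q$-expansions.
\item For $j\geq0$, the series $\sum_{(m,pR)=1}m^ja_mq^m$ is a $p$-adic modular form of weight $2+2j$. A $p$-adic limit of such forms lies in $V$ if their weight characters tend to the trivial character of $\BZ_p^\times$.
\item Summing a function in $V$ over the quotients by the $p$ non-canonical subgroups of order $p$ gives a function in $V$. On $q$-expansions this operation sends $\sum g_mq^m$ to $p\sum g_{pm}q^m$.
\end{enumerate}
Taking $j=2(p-1)p^\nu-1$ in (3) and letting $\nu\to\infty$, we obtain
$$G:=\sum_{(m,pR)=1}\frac{a_m}{m}\,q^m\ \in\ V.$$

\begin{lem}\label{GU}
The function $U$ of \eqref{defU} is given by an element of $V$, and $G-U\in tV$.
\end{lem}

\begin{proof}
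For $m\mid R^2$, the function $u(mz)$ takes the value $u(A/C[m])$ at an ordinary point $(A,C)$. It is regular on $Y^{\rm rig}$. Indeed, at a cusp of $Y$ the curve $A/C[m]$ is a Tate curve with canonical subgroup $\mu_{p^2}$, and the $q$-expansion of $u$ has constant term $1$. The congruence $\Delta(pz)\equiv\Delta(z)^p\pmod p$ and fact (1) give $u(mz)\in1+pV$. So the logarithm series for $u(mz)$ converges in $V$, and it commutes with evaluation at points. Thus $U\in V[1/p]$.

Write $\sigma_j(m)$ for the sum of the $j$-th powers of the divisors of $m$. We have $\log(\Delta/q)=-24\sum\sigma_{-1}(m)q^m$ and $\sum\sigma_{-1}(m)m^{-s}=\zeta(s)\zeta(s+1)$. The exponents in $u$ and the coefficients $\beta_m$ remove the Euler factors at $p$ and at the primes dividing $R$. Explicitly,
$$\log u=-24p\sum_{p\nmid m}\sigma_{-1}(m)q^m,\qquad U=\sum_{(m,pR)=1}\frac{\sigma_1(m)}{m}\,q^m .$$
For a prime $\ell\nmid pR$, the subgroup of order $t$ of $E(\BQ)$ injects into $E(\BF_\ell)$. So $a_\ell\equiv1+\ell\pmod t$. The Hecke recursion then gives $a_m\equiv\sigma_1(m)\pmod t$ whenever $(m,pR)=1$. Both assertions now follow from fact (1).
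\end{proof}

The next lemma is a form of the logarithm formula of \cite{BDP}. We prove it here because $p$ may divide $N$.

\begin{lem}\label{coleman}
Let $x$ be an ordinary point and let $y\in Y^{\rm rig}(\BC_p)$ lie above it. Then $\log_\omega\varphi(x)=G(y)$.
\end{lem}

\begin{proof}
Regard $\varphi$ as a map on $Y^{\rm rig}$ by fact (2), and put $\delta=\log_\omega\circ\,\varphi-G$. The differentials $\varphi^*\omega$ and $dG$ have the same $q$-expansion. Hence they agree on the connected curve $Y^{\rm rig}$.

Over $\BC_p$, each residue class of $Y^{\rm rig}$ is an open unit disc. An analytic map from such a disc to $E$ has image in one translate of the formal group of a semistable model of $E$. If that model has good reduction, this holds because there is no nonconstant map from a rational curve to its special fibre. If it is a Tate curve, the map lifts to $\mathbb G_m$, and an invertible function on an open disc is a constant times a function with values in $\{|z-1|<1\}$. On a translate of the formal group, $\log_\omega$ is given by a convergent power series. So $\delta$ is analytic on each residue disc, and it has zero differential. Therefore $\delta$ is constant on each residue disc.

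Let $A$ be the elliptic curve underlying $y$, and let $A'$ be its quotient by the canonical subgroup of order $p$. Then $A$ is the quotient of $A'$ by a non-canonical subgroup of order $p$. Give $A'$ the level structure which induces that of $y$. Let $y_1=y,y_2,\dots,y_p$ be the quotients of $A'$ by the $p$ non-canonical subgroups. All these subgroups reduce to the \'etale subgroup of order $p$ of the reduction of $A'$. So the $y_j$ lie in one residue disc, and
$$p\,\delta(y)=\log_\omega\Big(\sum_j\varphi(y_j)\Big)-\sum_jG(y_j).$$
The last sum is zero by fact (4). The first sum is a value of the morphism $X_0(N')\to E$ given by $z\mapsto\sum_{j\bmod p}\varphi((z+j)/p)$. This morphism pulls $\omega$ back to zero, because $f^\flat$ has no terms $q^m$ with $p\mid m$. It also sends $\infty$ to $0$, so it vanishes identically. Hence $\delta(y)=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{cong}, \ref{crit}, \ref{heegner} and \ref{main}}

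\subsubsection*{Proof of Theorem \ref{cong}}

Lemmas \ref{GU} and \ref{coleman} give $\log_\omega\varphi(x_\fa)\equiv U(x_\fa)\pmod{tO_{\BC_p}}$ for every $\fa$. Multiply by $\chi(\fa)$ and sum over $\Pic(O_c)$.

\subsubsection*{Proofs of Theorems \ref{crit} and \ref{heegner}}

In both cases Proposition \ref{val} gives $v(Q(d))<v(t)$. By Theorem \ref{cong} we have $\log_\omega P(d)\ne0$, and so $P(d)\ne0$. By \eqref{recip}, $P(d)$ is the sum in Theorem \ref{GZK} for the point $x=x_{O_c}$.

We check the hypothesis on complex multiplication. Suppose that $E$ has complex multiplication by an order in a field $K_0$. For every large prime $\ell$ inert in $K_0$ we have $a_\ell=0$, and hence $\ell\equiv-1\pmod t$. This forces $K_0=\BQ(\sqrt{-t})$. The prime $p$ ramifies in this field and is unramified in $M$, so $K_0\not\subset M$.

Thus Theorem \ref{GZK} applies. By Lemma \ref{dihedral}(2) we have $L(E_d/F,s)=L(E/K,\chi,s)$, so this function has a simple zero at $s=1$. The rank of $E_d(F)$ is the dimension of the $\eta_d$-eigenspace of $\BC\otimes E(M)$ for $\Gal(M/F)$. By the same lemma and Frobenius reciprocity, this equals the dimension of the $\chi$-eigenspace, which is one.

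Finally, consider the restriction map $\Sha(E_d/F)\to\Sha(E/M)$. Its kernel is killed by $4$ and is therefore finite. The element $\sigma^2$ acts by $-1$ on its image. So $z\mapsto1\otimes z-i\otimes\sigma z$ embeds the image in the $\chi$-eigenspace of $\BZ[i]\otimes\Sha(E/M)$, which is finite. This proves \eqref{rankone}.

\subsubsection*{Proof of Theorem \ref{main}}

\emph{Step 1. Reduction to a rational point of order $3$.} The Galois group of $\BQ$ acts on the kernel of the isogeny by a character of order at most $2$ which is unramified outside $3N$. The twist of $E$ by this character has a rational point of order $3$, and has good reduction outside $3N$. Replacing $E$ by this twist multiplies every parameter $d$ by a fixed rational number, which changes $\|d\|$ by a bounded factor. So we may assume that $E(\BQ)$ has a point of order $3$.

\medskip
\noindent\emph{Step 2. The family.} For each prime $\ell\ne3$ dividing $N$, choose $d_\ell\in(F\otimes\BQ_\ell)^\times$ as follows.
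\begin{itemize}
\item If $\ell\nmid D$, then $D$ is the norm of a unit of $O_F\otimes\BZ_\ell$. Let $d_\ell$ be $\ell$ times such a unit.
\item If $\ell\mid D$, then $-1$ is a local norm by hypothesis, and $-D$ is the norm of $\sqrt D$. Let $d_\ell$ be an element of norm $D$.
\end{itemize}
Let $\mathcal F$ be the set of classes $d$ with the following three properties. First, $d\in d_\ell\,(F\otimes\BQ_\ell)^{\times2}$ for each of these primes $\ell$. Second, every prime of $F$ above $3$ is inert in $F(\sqrt d)$. Third, if $D>0$, then $d>0>\bar d$. Every $d\in\mathcal F$ satisfies $Dd\bar d<0$ and conditions (a) and (b) of Theorem \ref{crit}. By Theorem \ref{DH}, the family $\mathcal F$ has positive density.

If $d\bar d=b^2$ with $b\in\BQ$, then $(d\pm b)^2=d\,(d+\bar d\pm2b)$. One of the two signs gives a nonzero value, so the class of $d$ comes from $\BQ^\times$. For a square-free integer $a$ we have $\|a\|\gg_F a^2$. So there are only $O(X^{1/2})$ such classes with $\|d\|\le X$, and the dihedral classes have relative density one in $\mathcal F$.

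\medskip
\noindent\emph{Step 3. The class numbers.} Theorem \ref{DH} applies to $\mathcal F$ with $r=1$. So the $3$-torsion in the relative class group of $F(\sqrt d)/F$ has average order $4/3$. This order is always at least $1$, and it is at least $3$ when $3\mid h(d)$. Hence the $d$ with $3\mid h(d)$ have upper relative density at most $1/6$ in $\mathcal F$.

The set $-3\mathcal F$ is again a family as in Theorem \ref{DH}, with $r=1$. For $d\in\mathcal F$ we have $\|{-3d}\|=9\|d\|$, because $\eta_{-3}$ has conductor $3O_F$ and $\eta_d$ is unramified above $3$. So the $d$ with $3\mid h(-3d)$ also have upper relative density at most $1/6$ in $\mathcal F$.

Therefore the hypotheses of Theorem \ref{crit} hold on a subset of $\mathcal F$ of lower relative density at least $2/3$. This proves Theorem \ref{main}.

\appendix

\section{Two formulae for $L'(\chi,0)$}

We keep the notation of \S\ref{sec2.1}. By Lemma \ref{dihedral}(2),
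$$L(\chi,s)=L(\chi^{-1},s)=\zeta_L(s)/\zeta_F(s).$$
The derivative at $s=0$ can thus be computed over $K$ or over $F$. Both computations are classical. We include them because Proposition \ref{val} depends on the exact constants.

\subsection{The limit formula}

\begin{prop}\label{klf}
With $\gamma(\fa)=\log\big(\Nm(\fa)^6|\Delta(\fa)|\big)$, we have
$$\sum_{\fa\in\Pic(O_c)}\chi(\fa)\gamma(\fa)=-12\,L'(\chi,0).$$
\end{prop}

\begin{proof}
Kronecker's first limit formula \cite[Chapter 20]{La}, moved to $s=0$ by the functional equation, says that
$$\sum_{0\ne\alpha\in\fa}\Big(\frac{\Nm\,\fa}{\Nm\,\alpha}\Big)^s=-1-\Big(\frac{\gamma(\fa)}6+\kappa\Big)s+O(s^2),$$
where $\kappa$ is independent of $\fa$. Multiply by $\chi(\fa)/2$ and sum over the classes. Since $O_c^\times=\{\pm1\}$, the left side becomes $\sum_\fb\chi(\fb)^{-1}\Nm(\fb)^{-s}$, where $\fb$ runs over all invertible integral ideals of $O_c$. It suffices to identify this series with $L(\chi^{-1},s)$.

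Both are Euler products, and their factors agree at the primes $\ell\nmid c$. Let $\ell\mid c$. Then $\chi$ is ramified at every prime above $\ell$, because its conjugate is $\chi^{-1}$. So the factor of $L(\chi^{-1},s)$ at $\ell$ is $1$. The factor of the series is a sum over the non-zero-divisors of the local ring $O_c\otimes\BZ_\ell$, taken modulo units. The units contribute $1$. The maximal ideal is $\ell\,O_{c/\ell}\otimes\BZ_\ell$, and it is stable under multiplication by $(O_{c/\ell}\otimes\BZ_\ell)^\times$. The character $\chi$ is nontrivial on this group, so the non-units contribute $0$.
\end{proof}

\subsection{The class number formula}

\begin{prop}\label{cnf}
We have
$$L'(\chi,0)^2=2^e\,h(d)^2\,\Big|\log|\varepsilon|-i\log|\sigma\varepsilon|\Big|^2\ \neq\ 0,$$
where $e=1$ if $D<0$, and $e\in\{0,2\}$ if $D>0$.
\end{prop}

\begin{proof}
The only subfields of $L$ which are Galois over $\BQ$ are $\BQ$ and $F$. So $L$ and $F$ have the same roots of unity. The class number formulae at $s=0$ then give
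$$L'(\chi,0)=h(d)\,\mathrm{Reg}(L)/\mathrm{Reg}(F).$$
Take an embedding of $L$ above the archimedean place of $F$ that splits, and let $\theta>0$ be the absolute value of $\log|\varepsilon|$ under it. The restrictions of $1$ and $\sigma$ to $L$ extend the two embeddings of $F$.

Suppose that $D<0$. Then $\varepsilon$ is a fundamental unit of the totally complex field $L$, and the ratio of the regulators is $2\theta$. Each of $\log|\varepsilon|$ and $\log|\sigma\varepsilon|$ equals $\pm\theta$. This gives $e=1$.

Suppose that $D>0$. Computing at the two real places of $L$, we find that the subgroup $O_F^\times\varepsilon^{\BZ}$ has regulator $2\theta\,\mathrm{Reg}(F)$. Taking norms to $F$ shows that its index in $O_L^\times$ is $1$ or $2$. So the ratio of the regulators is $2\theta$ or $\theta$. One of $\log|\varepsilon|$ and $\log|\sigma\varepsilon|$ equals $\pm\theta$. The other comes from the complex place of $L$, where $|\varepsilon|^2=|\Nm_{L/F}\varepsilon|=1$, so it is zero. This gives $e=2$ or $e=0$.
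\end{proof}

\begin{thebibliography}{99}

\bibitem{BDP} M. Bertolini, H. Darmon and K. Prasanna, {\em Generalized Heegner cycles and $p$-adic Rankin L-series}, Duke Math. J. 162 (2013), 1033--1148.

\bibitem{Bh} M. Bhargava, {\em The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005), 1031--1063.

\bibitem{BKLS} M. Bhargava, Z. Klagsbrun, R. Lemke Oliver and A. Shnidman, {\em $3$-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field}, Duke Math. J. 168 (2019), 2951--2989.

\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, {\em Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.

\bibitem{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, {\em On the modularity of elliptic curves over $\BQ$: wild $3$-adic exercises}, J. Amer. Math. Soc. 14 (2001), 843--939.

\bibitem{BT} A. Burungale and Y. Tian, {\em A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

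\bibitem{DRZ} H. Darmon, V. Rotger and Y. Zhao, {\em The Birch and Swinnerton-Dyer conjecture for $\BQ$-curves and Oda's period relations}, in Geometry and Analysis of Automorphic Forms of Several Variables, World Scientific, 2012.

\bibitem{DW} B. Datskovsky and D. Wright, {\em Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988), 116--138.

\bibitem{Go} D. Goldfeld, {\em Conjectures on elliptic curves over quadratic fields}, in Number Theory, Carbondale 1979, Lecture Notes in Math. 751, Springer, 1979.

\bibitem{Gr} B. Gross, {\em Heegner points on $X_0(N)$}, in Modular Forms (Durham, 1983), Ellis Horwood, 1984.

\bibitem{GZ} B. Gross and D. Zagier, {\em Heegner points and derivatives of L-series}, Invent. Math. 84 (1986), 225--320.

\bibitem{GRZ} X. Guitart, V. Rotger and Y. Zhao, {\em Almost totally complex points on elliptic curves}, arXiv:1204.3402.

\bibitem{He} K. Heegner, {\em Diophantische Analysis und Modulfunktionen}, Math. Z. 56 (1952), 227--253.

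\bibitem{Ka1} N. Katz, {\em $p$-adic properties of modular schemes and modular forms}, in Modular Functions of One Variable III, Lecture Notes in Math. 350, Springer, 1973.

\bibitem{Ka2} N. Katz, {\em $p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976), 459--571.

\bibitem{Ko} V. Kolyvagin, {\em Euler systems}, in The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem{KP} P. Koymans and C. Pagano, {\em Elliptic curves of rank one over number fields}, preprint, 2025.

\bibitem{Kr} D. Kriz, {\em Generalized Heegner cycles at Eisenstein primes and the Katz $p$-adic L-function}, Algebra Number Theory 10 (2016), 309--374.

\bibitem{KL} D. Kriz and C. Li, {\em Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma 7 (2019), e15.

\bibitem{La} S. Lang, {\em Elliptic Functions}, second edition, Graduate Texts in Math. 112, Springer, 1987.

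\bibitem{Ma} B. Mazur, {\em On the arithmetic of special values of L functions}, Invent. Math. 55 (1979), 207--240.

\bibitem{Ne} J. Nekov\'a\v r, {\em The Euler system method for CM points on Shimura curves}, in L-functions and Galois Representations, London Math. Soc. Lecture Note Ser. 320, Cambridge Univ. Press, 2007, 471--547.

\bibitem{OA} OpenAI, {\em Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, September 2026, github.com/openai/math.

\bibitem{Sh} T. Shintani, {\em On certain ray class invariants of real quadratic fields}, J. Math. Soc. Japan 30 (1978), 139--167.

\bibitem{Sm1} A. Smith, {\em The congruent numbers have positive natural density}, arXiv:1603.08479.

\bibitem{Sm2} A. Smith, {\em The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.

\bibitem{Sm3} A. Smith, {\em The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, preprint, 2025.

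\bibitem{Ti} Y. Tian, {\em Congruent numbers and Heegner points}, Cambridge J. Math. 2 (2014), 117--161.

\bibitem{TYZ} Y. Tian, X. Yuan and S. Zhang, {\em Genus periods, genus points and congruent number problem}, Asian J. Math. 21 (2017), 721--774.

\bibitem{YZZ} X. Yuan, S. Zhang and W. Zhang, {\em The Gross--Zagier Formula on Shimura Curves}, Ann. of Math. Studies 184, Princeton Univ. Press, 2013.

\bibitem{Zy} D. Zywina, {\em Rank one elliptic curves and rank stability}, preprint, 2025.

\end{thebibliography}
\end{document}
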